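# Real rank zero without comparison, cancellation or dichotomy

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the corona of every nonunital, σ-unital, simple C\*-algebra of stable rank one has real rank zero. No comparison or trace hypothesis is needed, so the proof applies to Villadsen algebras. We use it to construct three simple separable unital C\*-algebras of real rank zero. The first is nuclear, has stable rank one, and fails strict comparison. The second is finite but not stably finite. The third is stably finite but fails cancellation.

## 1. Introduction

We write $p\precsim q$ for Murray–von Neumann subequivalence of projections in matrix algebras, and $n\cdot p$ for the direct sum of $n$ copies of $p$.

Kaftal, Ng and Zhang [KNZ] study comparison and projections in the multiplier algebra $M(J)$ of a simple C\*-algebra $J$. Their application to projections assumes real rank zero, stable rank one, strict comparison and finitely many extremal traces. Two older problems lie behind these hypotheses.

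**When does the corona have real rank zero?** Brown and Pedersen [BP] conjectured that $M(J)/J$ has real rank zero whenever $J$ does. Thiel [Th1] found nonsimple counterexamples. For σ-unital simple $J$, the conclusion was known:

- when $J$ is purely infinite (Zhang [Zh]);
- when $J$ has both real rank zero and stable rank one (Lin [Li]);
- for the stabilized Jiang–Su algebra (Lin–Ng [LN]), and for further regular algebras with purely infinite corona (Ng [Ng]).

Fu [Fu] obtained a tracial form of real rank zero from stable rank one.

**Does real rank zero force regularity?** Simple C\*-algebras can have perforated $K_0$ [V1], can be stably finite of higher stable rank [V2], and can contain both finite and infinite projections [R2]. No such example of real rank zero was known; Rørdam's nuclear example does not have real rank zero [R4]. The following questions are recorded as open in [ABCPV, §1.3].

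1. Does every simple C\*-algebra of real rank zero have strict comparison? If it is also separable, nuclear and non-elementary, is it $\mathcal Z$-stable [STW, Problem XXX]? In that case the two properties are equivalent, by the recent proofs of the Toms–Winter conjecture [OA, Th2, E+].
2. Is every simple C\*-algebra of real rank zero stably finite or purely infinite? This is Rørdam's dichotomy problem; see [STW, Problem XXIX]. The answer is positive under the corona factorization property [OPR].
3. Is every C\*-algebra of real rank zero separative [AGOP]? This means that $2x=x+y=2y$ implies $x=y$ for classes of projections. For simple stably finite algebras it is equivalent to cancellation.

We remove real rank zero from Lin's theorem and answer all three questions negatively.

A *sign* of a self-adjoint element $x$ is a self-adjoint unitary $s$ with $sx=|x|$. For $\delta>0$, the element $x+\delta s=s(|x|+\delta)$ is then self-adjoint and invertible, with inverse of norm at most $1/\delta$.

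**Theorem A.** *Let $J$ be a nonunital, σ-unital, simple C\*-algebra of stable rank one. Let $h\in M(J)$ be self-adjoint and not invertible modulo $J$. Then there are self-adjoint $d\in J$ of arbitrarily small norm such that $h+d$ has a sign in $M(J)$. Consequently $M(J)/J$ has real rank zero.*

**Theorem B.** *There is a simple, separable, unital, nuclear C\*-algebra of real rank zero and stable rank one, satisfying the UCT, with projections $p,q$ such that $3\cdot p\precsim2\cdot q$ but $p\not\precsim q$. It fails strict comparison, its $K_0$-group is not weakly unperforated, and it is not $\mathcal Z$-stable.*

**Theorem C.** *There is a simple, separable, unital C\*-algebra $B$ of real rank zero such that $B$ is finite and $M_2(B)$ is infinite. It is not separative.*

**Theorem D.** *There is a simple, separable, unital C\*-algebra of real rank zero with a faithful tracial state that fails cancellation of projections. In particular, it is stably finite and does not have stable rank one.*

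Unital C\*-algebras of real rank zero are exchange rings [AGOP], so Theorem C also gives a non-separative exchange ring. We do not claim that the algebras in Theorems C and D are nuclear or exact.

We use standard facts on stable rank, nuclearity and multiplier algebras from [Bl]. In particular, stable rank one implies cancellation and passes to matrix algebras, stabilizations, hereditary subalgebras and inductive limits.

## 2. Proof of Theorem A

We perturb $h$ so that its kernel, in every representation, is almost annihilated by a prescribed element of $J$. Baire's theorem then removes the kernel altogether. Two classical devices appear: Hessenberg reduction of a unitary matrix, and the Livšic characteristic function of a dissipative operator.

Let $D$ be a unital C\*-algebra of stable rank one. Call a unitary $V\in M_N(D)$ *admissible* if $|V-1|^2+e_{11}$ is invertible. Equivalently, in every unital representation of $D$ on a space $H$, the only $\xi\in H^N$ with $V\xi=\xi$ and $\xi_1=0$ is zero.

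**Lemma 2.1.** *Admissible unitaries are dense in the unitary group of $M_N(D)$.*

*Proof.* Gram–Schmidt orthonormalization of rows is a continuous retraction from invertible matrices over $D$ onto unitaries. It replaces the first row $r$ by $(rr^*)^{-1/2}r$.

We induct on $N$, the case $N=1$ being trivial. Let $N\ge2$ and let $V$ be unitary. By perturbing $V_{12}$ and applying Gram–Schmidt, we may assume that $V_{12}$ is invertible.

Then $r=(V_{12},\dots,V_{1N})$ is the first row of an invertible triangular matrix. So there is a unitary $T\in M_{N-1}(D)$ with first row $\rho^{-1}r$, where $\rho=(rr^*)^{1/2}$. Conjugation by $1\oplus T$ preserves admissibility. We may therefore assume that $V$ has first row $(\alpha,\rho,0,\dots,0)$, with $\rho$ invertible.

Gram–Schmidt applied to $\left(\begin{smallmatrix}\alpha&\rho\\1&0\end{smallmatrix}\right)$ gives a unitary $G\in M_2(D)$ with first row $(\alpha,\rho)$. Hence
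$$V=(1\oplus V_1)(G\oplus1_{N-2})$$
for a unitary $V_1\in M_{N-1}(D)$. Perturb $V_1$ to be admissible.

Suppose $V\xi=\xi$ and $\xi_1=0$. The first coordinate gives $\rho\xi_2=0$, so $\xi_2=0$. Thus $G\oplus1$ fixes $\xi$, and $V_1$ fixes $(\xi_2,\dots,\xi_N)$. Admissibility of $V_1$ gives $\xi=0$. ∎

The constant in the next lemma is independent of $W$. This is essential.

**Lemma 2.2.** *For every unitary $W\in M_N(D)$ there are a self-adjoint contraction $k\in M_N(D)$ and a row $z\in M_{1,N}(D)$ such that, in every unital representation,*
$$z\beta=0\quad\Longrightarrow\quad\|\beta\|\le3\,\|W(k-i)\beta-(k+i)\beta\|.$$

*Proof.* Choose an admissible $V_0$ with $\|V_0+W\|\le\frac12$, and $\mu>0$ with $|V_0-1|^2+e_{11}\ge2\mu$. Choose a continuous $g:\mathbb T\to[0,1]$ that is supported where $|\lambda-1|^2\le\mu$ and equals $1$ on an arc $\Gamma=\{e^{it}:|t|\le t_0\}$, where $0<t_0<\frac12$. Then
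$$g(V_0)e_{11}g(V_0)\ge\mu\, g(V_0)^2 .$$
Let $z_0$ be the first row of $g(V_0)$. If $z_0\alpha=0$, then $g(V_0)\alpha=0$, so the spectral measure of $V_0$ at $\alpha$ vanishes on $\Gamma$.

Define $\varphi:\mathbb T\to\mathbb T$ by stretching $\Gamma$ over the arc $|t|\le\frac12$, collapsing the rest of that arc to its endpoints, and fixing all other points. Then $\varphi$ is continuous, $|\varphi(\lambda)-\lambda|\le\frac12$ everywhere, and $|\varphi(\lambda)-1|\ge\frac13$ off $\Gamma$. So $V=\varphi(V_0)$ satisfies $\|V+W\|\le1$, and
$$z_0\alpha=0\quad\Longrightarrow\quad\|\alpha\|\le3\|(V-1)\alpha\|.$$

The unitary $Z=WV^*$ has $\|Z+1\|\le1$. Thus $k=i(Z+1)(Z-1)^{-1}$ is a self-adjoint contraction, and $Z(k-i)=k+i$. Put $z=z_0(k-i)$. If $z\beta=0$ and $\alpha=(k-i)\beta$, then
$$\|\beta\|\le\|\alpha\|\le3\|Z(V-1)\alpha\|=3\|W\alpha-(k+i)\beta\|.\qquad∎$$

**Proposition 2.3.** *Let $J,h$ be as in Theorem A, let $a\in J$, and let $0<\eta<1$. There is $h'\in h+J_{sa}$ with $\|h'-h\|\le4\eta$ such that, in every unital representation of $M(J)$,*
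$$h'\xi=0\quad\Longrightarrow\quad\|a\xi\|\le3\eta\|\xi\|.$$

*Proof.* **Step 1: a region on which $h$ vanishes.** Since $h^2+a^*a$ is not invertible, $f=(\eta^2-h^2-a^*a)_+$ is nonzero. Hence so is $\overline{fJf}$. In this algebra choose positive contractions $e$ and $c\ne0$ with $ec=c$. Since $e$ is supported under the spectral projection of $h^2+a^*a$ for $[0,\eta^2)$, we have $\|he\|,\|ae\|\le\eta$. Put $h_1=(1-e)h(1-e)$. Then
$$h_1-h\in J,\qquad\|h_1-h\|\le2\eta,\qquad h_1c=0.$$

By simplicity there are $x_j,y_j\in J$ with $\|a-\sum_{j=1}^Nx_jcy_j\|\le\eta$. Let $v$ be the column with entries $v_j=\lambda cy_j(1-e)$, where $\lambda>0$ is so small that $\|v\|^2\le\eta$. Then $vc=0$, and there is a constant $L$ such that
$$\|a\xi\|\le2\eta\|\xi\|+L\|v\xi\| \tag{2.1}$$
in every representation. Fix $0<\delta\le\eta/2$ with $30L\delta^{1/4}\le\eta$.

**Step 2: the perturbation.** Put $G=(h_1+iv^*v+i\delta)^{-1}$. Then $\|G\|\le1/\delta$ and
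$$G-G^*=-2iG^*(v^*v+\delta)G.$$
This identity gives $\|vG\|\le\delta^{-1/2}$. It also shows that
$$S=1-2ivGv^*$$
satisfies $S^*S=1-4\delta vG^*Gv^*$, so $S$ is a contraction.

The entries of $S$ lie in $D=\overline{cJc}+\mathbb C1$, which has stable rank one. Approximating $S$ by invertibles, we find a unitary $W\in M_N(D)$ with $\|S-W|S|\|\le\delta$. Take $k,z$ from Lemma 2.2. Let $t$ be a strictly positive scalar multiple of $zv$ with $\|t\|\le\delta$, and put
$$h_2=h_1+v^*kv,\qquad h'=h_2+t+t^*.$$
Then $h'\in h+J_{sa}$ and $\|h'-h\|\le4\eta$. We have $t\in\overline{cJ}$ and $tc=h_2c=0$. Therefore $t^2=0$ and $h_2t=0$.

**Step 3: the kernel.** Let $\xi$ be a unit vector with $h'\xi=0$. Applying $t^*$ gives $t^*t\xi=0$. Thus $t\xi=0$ and $h_2\xi=-t^*\xi$.

Put $\beta=v\xi$ and $\alpha=(k-i)\beta$. Then $z\beta=0$ and $\|\alpha\|=\|(k+i)\beta\|\le2$. Moreover,
$$G^{-1}\xi=-v^*\alpha+\zeta,\qquad\text{where }\zeta=i\delta\xi-t^*\xi,\quad\|\zeta\|\le2\delta.$$
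Applying $vG$ gives $\beta=-vGv^*\alpha+vG\zeta$. Hence $S\alpha=(k+i)\beta-2ivG\zeta$, and
$$\|S\alpha-(k+i)\beta\|\le4\delta^{1/2}.$$
In particular $\|\alpha\|-\|S\alpha\|\le4\delta^{1/2}$. Since $(1-|S|)^2\le1-|S|^2$,
$$\|(1-|S|)\alpha\|^2\le\|\alpha\|^2-\|S\alpha\|^2\le16\delta^{1/2}.$$
Combining these estimates,
$$\|W\alpha-(k+i)\beta\|\le4\delta^{1/4}+2\delta+4\delta^{1/2}\le10\delta^{1/4}.$$
Lemma 2.2 gives $\|v\xi\|\le30\delta^{1/4}$, and (2.1) finishes the proof. ∎

*Proof of Theorem A.* Let $a\in J$ be strictly positive. The sets
$$O_n=\{d\in J_{sa}:\operatorname{dist}(a,J(h+d))<1/n\}$$
are open. To see that they are dense, apply Proposition 2.3 to any $h+d$ with $d\in J_{sa}$, obtaining $h'$. Put $f_m=(1-mh'^2)_+$. Then $a(1-f_m)\in Jh'$.

We claim that $\liminf_m\|af_m\|\le3\eta$. Otherwise, a weak\* cluster point of suitable vector states from the ranges of the $f_m$ is a state $\omega$ of $M(J)$ with $\omega(h'^2)=0$ and $\omega(a^*a)>9\eta^2$. Its GNS vector contradicts the proposition. So $\operatorname{dist}(a,Jh')\le3\eta$, and density follows.

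By Baire's theorem there are arbitrarily small $d\in\bigcap_nO_n$. For $x=h+d$, the closed left ideal $\overline{Jx}$ contains $a$, so it equals $J$.

The self-adjoint contractions $s_m=x(x^2+1/m)^{-1/2}$ satisfy $xs_m\to|x|$ and $|x|s_m\to x$ in norm. Since $Jx$ is dense, they converge strictly to a self-adjoint $s\in M(J)$ with $xs=|x|$ and $xs^2=x$. Density of $Jx$ gives $s^2=1$, so $s$ is a sign of $x$.

Finally, every noninvertible self-adjoint element of $M(J)/J$ lifts to such an $h$. It is therefore approximated by the images of the invertible self-adjoint elements $x+\delta s$. ∎

## 3. A Villadsen algebra

This section is a variant of the constructions in [V1, R1]. Fix positive integers $k_1,k_2,\dots$ in which every positive integer occurs infinitely often, with $k_1=k_2=k_3=1$. For a UHF algebra $U$, let $\operatorname{Tr}$ be the trace on $U\otimes\mathbb K$ with $\operatorname{Tr}(1\otimes e_{11})=1$.

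**Proposition 3.1.** *There are a simple separable unital AH algebra $A$ of stable rank one, an infinite-dimensional unital UHF subalgebra $U\subset A$, and projections $p_i$ in matrix algebras over $A$, such that:*

(a) $1_A\precsim(k_i+1)\cdot p_i$ *for every $i$;*

(b) $1_A\not\precsim r\oplus k_1\cdot p_1\oplus\dots\oplus k_n\cdot p_n$ *for every $n$ and every projection $r\in U\otimes\mathbb K$ with $\operatorname{Tr}(r)\le\frac12$.*

*Proof.* Put $K_i=k_1+\dots+k_i$, and choose positive integers $m_i$ with $\sum_{i\ge0}K_i/(m_i+1)<\frac12$. Let $X_0$ be a point, let $n_0=1$, and set
$$n_{i+1}=(m_i+1)n_i,\qquad X_{i+1}=X_i^{m_i}\times(\mathbb{CP}^{k_{i+1}})^{n_{i+1}}.$$
Let $A$ be the limit of the algebras $M_{n_i}(C(X_i))$ under the maps
$$f\mapsto\operatorname{diag}(f\circ\pi_1,\dots,f\circ\pi_{m_i},f(x_i)),$$
where the $\pi_j$ are the coordinate projections onto $X_i$.

Choose the points $x_j$ so that, for each $i$, their images in $X_i$ under iterated first-coordinate projections are dense. Every nonzero element then eventually becomes nowhere zero, so $A$ is simple. Simple unital AH algebras with diagonal connecting maps have stable rank one [EHT]. The constant functions give $U$.

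Let $p_i$ correspond to the sum of the $n_i$ line bundles $\mathcal O(1)$ pulled back from the new projective factors of $X_i$. The bundle $\mathcal O(1)^{\oplus(k+1)}$ over $\mathbb{CP}^k$ has a nowhere vanishing section. This proves (a).

Over $X_i$, the projection $\bigoplus_{j\le i}k_j\cdot p_j$ has rank $K_in_i$. Inductively it is the sum of a bundle $F_i$ and a trivial bundle of rank $t_i$, where $F_0=0$, $t_0=0$, and
$$t_{i+1}=m_it_i+K_in_i.$$
Here $F_{i+1}$ is the external direct sum of $m_i$ copies of $F_i$ and $n_{i+1}$ copies of $\mathcal O(1)^{\oplus k_{i+1}}$. By the Künneth formula, each $F_i$ has nonzero top Chern class. The choice of the $m_i$ gives $t_i<n_i/2$.

If (b) failed, it would fail at some stage $i\ge n$, with $r$ represented by a trivial bundle of rank at most $n_i/2$. Then $F_i$ would be stably isomorphic to a bundle of smaller rank. Its top Chern class would vanish, a contradiction. ∎

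From now on put
$$\mathcal K=A\otimes\mathbb K,\qquad\mathcal M=M(\mathcal K),\qquad\theta=1_A\otimes e_{11}.$$
If $P\in\mathcal M\setminus\mathcal K$ is a projection, Theorem A applies to $P\mathcal KP$, whose multiplier algebra is $P\mathcal MP$. If $\theta$ is subequivalent to a strictly convergent sum of orthogonal projections in $\mathcal K$, then it is subequivalent to a finite partial sum.

## 4. The nuclear example

As in Goodearl's construction [Go], each connecting map adds a summand of small trace. Theorem A supplies the new projections. We keep the building blocks nuclear by keeping their images in the corona AF.

Write $x\mapsto\bar x$ for the quotient map onto $\mathcal Q=\mathcal M/\mathcal K$, and put $\mathcal N=M(U\otimes\mathbb K)\subset\mathcal M$. Call a projection $P\in\mathcal N$ *flat* if it is a strict sum of infinitely many nonzero orthogonal projections $r_n\in U\otimes\mathbb K$, with $\operatorname{Tr}(P)=\sum_n\operatorname{Tr}(r_n)<\infty$. Flat projections do not lie in $\mathcal K$.

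Projections in $U\otimes\mathbb K$ are compared by their traces, and these traces are dense in $\mathbb R_+$. So flat projections of every positive trace exist. Two flat projections of equal trace $t$ are equivalent in $\mathcal N$: take a common refinement of the corresponding partitions of $[0,t)$ and sum the resulting partial isometries.

It follows that a flat projection can be split into finitely many flat projections with any prescribed positive traces of the correct sum. Also $\bar P\precsim\bar P'$ for any flat $P,P'$, since $P$ has tails of arbitrarily small trace.

**Lemma 4.1.** *Let $C$ be a simple unital infinite-dimensional AF algebra, $x\in C_{sa}$ noninvertible, $R$ flat, and $\varepsilon>0$. There are a unital homomorphism $\sigma:C\to R\mathcal NR$ and orthogonal flat projections $e',e''\le R$ such that $e=e'+e''$ satisfies*
$$\bar e\,\bar\sigma(C)\,\bar e\subset\mathbb C\bar e,\qquad\|\sigma(x)e\|<\varepsilon.$$

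*Proof.* Write $C=\overline{\bigcup C_n}$ with increasing unital finite-dimensional subalgebras, and fix a tracial state $\tau_C$. By the preceding remarks, there is a unital homomorphism $C_n\to R\mathcal NR$ taking each nonzero projection $f$ to a flat projection of trace $\tau_C(f)\operatorname{Tr}(R)$. It is unique up to unitary equivalence. Conjugating successively makes these maps compatible, which gives $\sigma$.

Approximating $x$ in some $C_{n_1}$, we find a minimal projection $f_1\in C_{n_1}$ with $\|xf_1\|<\varepsilon$. Since $C$ has no minimal projections, we can continue to a strictly decreasing sequence $(f_l)$, with $f_l$ minimal in $C_{n_l}$ and $n_l\to\infty$.

Fix a strictly positive $b\in U\otimes\mathbb K$. Each flat projection $\sigma(f_l-f_{l+1})$ has a nonzero subprojection $e_l\in U\otimes\mathbb K$ with $\|e_lb\|<2^{-l}$. The sums $e'=\sum e_{2l}$ and $e''=\sum e_{2l-1}$ converge strictly and are flat. We have $e\le\sigma(f_1)$, and $\bar e\le\bar\sigma(f_l)$ for every $l$. As $f_lC_{n_l}f_l=\mathbb Cf_l$, both conclusions follow. ∎

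**Lemma 4.2.** *Let $C,T\subset\mathcal Q$ be separable AF algebras. Suppose $T$ has a unit $u$ and $uCu\subset T$. Then $C^*(C,T)$ is AF.*

*Proof.* Inspection of words gives $uC^*(C,T)u=T$. So the ideal generated by $u$ is stably isomorphic to $T$, and is AF. The quotient by this ideal is a quotient of $C$. Extensions of AF algebras by AF algebras are AF [Br]. ∎

A *block* is a pair $(P,B)$, where $P$ is flat, $B$ is a C\*-algebra with $P\mathcal KP+\mathbb CP\subset B\subset P\mathcal MP$, and $\bar B$ is a separable AF algebra.

Such a $B$ is separable, nuclear and satisfies the UCT, because $P\mathcal KP$ and $\bar B$ do. It also has stable rank one. Indeed, any $b\in B$ can be perturbed so that $\bar b$ is invertible. The invertible group of $\bar B$ is connected, so $\bar b$ lifts to an invertible $g$. Then $g^{-1}b\in P+P\mathcal KP$ is a limit of invertibles.

A tracial state of $A$ induces a faithful trace on $\mathcal M$ that is finite on $P$. Thus $B$ has a faithful tracial state, which is amenable by nuclearity. Schafhauser's theorem [Sc, Theorem A] says that every separable exact UCT algebra with a faithful amenable trace embeds in a simple unital AF algebra. So $B$ embeds in such an algebra, and we can make the embedding unital by passing to a corner.

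**Proposition 4.3.** *Let $(P,B)$ be a block, $R$ a flat projection orthogonal to $P$, $h\in B_{sa}$, and $\varepsilon>0$. There are a block $(P+R,B')$ and a unital homomorphism*
$$\phi:B\to B',\qquad\phi(b)=b+\pi(b),\quad\pi(b)\in R\mathcal MR,$$
*such that $\phi(b)$ is full for every $b\neq0$, and $\phi(h)$ is within $3\varepsilon$ of an invertible self-adjoint element of $B'$.*

*Proof.* If $h$ is invertible, the last requirement is automatic, and we replace $h$ by $0$. So assume that $h$ is not invertible.

Take a unital embedding $j:B\to C$ into a simple AF algebra. Apply Lemma 4.1 to $j(h)$, and put $\pi=\sigma\circ j$ and $P'=P+R$. Choose $w\in\mathcal Q$ with $w^*w=\bar P$ and $ww^*\le\bar e''$. Then $C^*(\bar B,w)\cong M_2(\bar B)$.

For a self-adjoint unitary $s_0$ of $\bar e'\mathcal Q\bar e'$, put
$$T(s_0)=C^*(\bar B,w)\oplus C^*(s_0),\qquad D(s_0)=C^*(\bar\sigma(C),T(s_0)).$$
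The unit $\bar P+ww^*+\bar e'$ of $T(s_0)$ compresses $\bar\sigma(C)$ into $\mathbb C(ww^*+\bar e')$. By Lemma 4.2, $D(s_0)$ is AF. Its unit is $\bar P'$, and it contains $D(\bar e')$, which in turn contains $\bar\phi(B)$.

We have $\|\bar\phi(h)\bar e'\|<\varepsilon$, and the corner of $D(\bar e')$ cut down by $\bar P'-\bar e'$ has real rank zero. So there is a self-adjoint $y$, invertible in that corner, with $\|y-\bar\phi(h)\|<2\varepsilon$. It is not invertible in $\bar P'\mathcal Q\bar P'$, since $\bar e'\ne0$.

By Theorem A, $y$ has a self-adjoint lift $x\in P'\mathcal MP'$ that satisfies $\|x-\phi(h)\|<2\varepsilon$ and has a sign $s$. The equation $\bar sy=|y|$ forces
$$\bar s=\operatorname{sgn}(y)+s_0$$
for a self-adjoint unitary $s_0$ of $\bar e'\mathcal Q\bar e'$. Let $B'$ be the preimage of $D(s_0)$ in $P'\mathcal MP'$. Then $(P',B')$ is a block containing $\phi(B)$ and the invertible self-adjoint element $x+\varepsilon s$.

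Let $b\ne0$. Since $\sigma(C)\subset B'$, the ideal generated by $\phi(b)$ contains $R\phi(b)=\sigma(j(b))$. It therefore contains $R$, by simplicity of $C$. It also contains the simple essential ideal $P'\mathcal KP'$. Modulo that ideal it contains both $\bar R$ and $w^*\bar Rw=\bar P$. Hence it is all of $B'$. ∎

*Proof of Theorem B.* Put $p=\theta$ and $q=p_1\oplus p_2\oplus p_3$, viewed in a corner $M_d(A)\subset\mathcal K$. Proposition 3.1(a) gives $3\cdot p\precsim2\cdot q$.

Choose mutually orthogonal flat projections $R_0,R_1,\dots$, orthogonal to $1_d$, with $\sum\operatorname{Tr}(R_n)\le\frac12$. Put $P_n=1_d+R_0+\dots+R_n$ and $B_0=P_0\mathcal KP_0+\mathbb CP_0$.

Apply Proposition 4.3 repeatedly to obtain blocks $(P_n,B_n)$. By a diagonal enumeration, arrange that each member of a countable dense subset of each $(B_n)_{sa}$ is treated at later stages with arbitrarily small $\varepsilon$. The limit $B$ then has real rank zero. It is simple because the connecting maps take nonzero elements to full elements. Nuclearity, the UCT and stable rank one pass to the limit.

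The image of $p$ in $B_n$ dominates $\theta$, while the image of $q$ lies under $q+R_1+\dots+R_n$. If $p\precsim q$ in $B$, then this holds in some $B_n$, so
$$\theta\precsim q+R_1+\dots+R_n\quad\text{in }\mathcal M.$$
Passing to a finite partial sum contradicts Proposition 3.1(b). Thus $p\not\precsim q$ in $B$.

Every normalized quasitrace satisfies $\tau(p)\le\frac23\tau(q)<\tau(q)$, so strict comparison fails. The class $g=[q]-[p]$ has $2g\ge[p]>0$, but $g$ is not positive, by cancellation. Finally, $\mathcal Z$-stable algebras have almost unperforated projection monoids [R3], so $B$ is not $\mathcal Z$-stable. ∎

## 5. Failure of dichotomy and cancellation

We now adjoin, one at a time, universal generators that force real rank zero and simplicity. This resembles Wehrung's embedding of monoids into refinement monoids [We]. Homomorphisms into corners of $\mathcal M$ show that unwanted subequivalences never appear. The use of infinite sums of independent twisted copies to obtain fullness comes from [R2]. The approximation property below is modelled on the Exel–Loring characterization of residually finite-dimensional (RFD) algebras [EL].

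In this section the algebras $B,B'$ are nonzero, separable and unital, and all representations are unital.

### 5.1. Models

Choose projections $Q_i\sim k_i\cdot p_i$ in disjoint diagonal matrix blocks of $\mathcal K$. Call $I\subset\mathbb N$ *rich* if $\{i\in I:k_i=k\}$ is infinite for every $k$. For rich $I$, put
$$P_I=\sum_{i\in I}Q_i,\qquad M_I=P_I\mathcal MP_I.$$
Proposition 3.1 gives
$$\theta\precsim2\cdot P_I,\qquad\theta\not\precsim P_I. \tag{5.1}$$

Let $\mathbf M=\prod_{I\text{ rich}}M_I$. For each rich $I$, fix partitions $I=I'\sqcup I''$ and $I=\bigsqcup_{l\ge1}I_l$ into rich sets. The formulas
$$(x\oplus y)_I=x_{I'}+y_{I''},\qquad\Big(\bigoplus_lx^l\Big)_I=\sum_lx^l_{I_l}$$
define unital homomorphisms $\mathbf M\oplus\mathbf M\to\mathbf M$ and $\ell^\infty(\mathbf M)\to\mathbf M$.

Call a projection $q\in\mathbf M$ *uniform* if every $q_I$ lies in $\mathcal K$ and there is a single $N$ with $\theta\precsim N\cdot q_I$ for all $I$. Call a projection $f$ in a matrix algebra over $\mathbf M$ *large* if $1_{\mathcal M}\precsim f_I$ for all $I$.

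Every projection over $\mathbf M$ is subequivalent to any large one. If $q$ is uniform, so is $q\oplus0$; if $f$ is large, so is $0\oplus f$. Moreover, for a projection $f\in\mathbf M$,
$$\theta\precsim N\cdot f_I\text{ for all }I\quad\Longrightarrow\quad N\cdot(f\oplus f\oplus\cdots)\text{ is large}. \tag{5.2}$$
To see this, take partial isometries witnessing $1_A\otimes e_{ll}\precsim N\cdot f_{I_l}$ and sum them strictly. In particular, $2\cdot1_{\mathbf M}$ is large.

A *model* of $B$ is a unital homomorphism $\psi:B\to\mathbf M$. A *frame* on a Hilbert space $H$ is a linear map $V:H\to\mathbf M$ such that
$$V(\xi)^*V(\eta)=\langle E\eta,E\xi\rangle\,q,$$
where $q$ is uniform and $E$ is a finite-rank projection. We call $EH$ its support. For an orthonormal basis $(\xi_a)$ of the support and $T\in B(H)$, put
$$T^V=\sum_{a,b}\langle T\xi_b,\xi_a\rangle V(\xi_a)V(\xi_b)^*.$$
The map $T\mapsto T^V$ is completely positive and contractive. All coordinates of $T^V$ lie in $\mathcal K$, and $T^VV(\xi)=V(TE\xi)$.

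A representation $\pi$ of $B$ on $H$ is *approximable* if, for all finite $F\subset B$, finite $\Omega\subset H$ and $\gamma>0$, there are a model $\psi$ and a frame $V$ with support containing $\Omega$ such that
$$\|\psi(b)V(\xi)-V(\pi(b)\xi)\|<\gamma\qquad(b\in F,\ \xi\in\Omega).$$
Call $B$ *good* if all its representations are approximable. A good algebra has a model.

Frames exist with any support of finite dimension $k\ge1$. Indeed, for each $I$ choose $i\in I$ with $k_i=k$, and use the $k$ copies of $p_i$ under $Q_i$. Uniformity is Proposition 3.1(a). Hence $\mathbb C$ is good. So is $\mathbb C^2$: for its generating projection $e$, choose a $\pi(e)$-invariant support and put $\psi(e)=\pi(e)^V$.

We also use the *matrix version* of these definitions. There $\mathbf M$ is replaced by arbitrary complex matrix algebras, $q$ has rank one, and $\oplus$ is the usual direct sum.

**Lemma 5.1.** *Let $\mathcal R$ be a jointly faithful class of representations of $B$, closed under finite direct sums. If its members are approximable, then all representations are approximable. The same holds in the matrix version.*

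*Proof.* The vector states of members of $\mathcal R$ form a convex set that detects positivity, so they are weak\* dense in the state space. Apply this to cyclic summands of a given representation $\pi$ and take finite direct sums. This shows that any finitely many matrix coefficients of $\pi$ can be approximated by those of a member of $\mathcal R$.

Given $F,\Omega$, let $H_1=\operatorname{span}(\Omega\cup\pi(F)\Omega)$. Approximate the coefficients of $1$, $b$ and $b^*b$, for $b\in F$, on a basis of $H_1$, and orthonormalize. We obtain $\pi'\in\mathcal R$ and an isometry $u$ from $H_1$ into its space, with $\|\pi'(b)u\xi-u\pi(b)\xi\|$ as small as desired for $b\in F$ and $\xi\in\Omega$.

Choose a model and frame $V$ approximating $\pi'$ on $F$ and $u\Omega$, with support containing $uH_1$. The same model and the frame $V\circ u\circ E_{H_1}$ approximate $\pi$. ∎

In particular, $B$ is RFD if and only if all its representations are approximable in the matrix version.

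For an approximable $\pi$, choose a net $(\psi_\lambda,V_\lambda)$ indexed by the triples $\lambda=(F,\Omega,\gamma)$. For a bounded net $(x_\lambda)$ and $T\in B(H)$, write $x_\lambda\rightsquigarrow T$ if
$$\|x_\lambda V_\lambda(\xi)-V_\lambda(T\xi)\|+\|x_\lambda^*V_\lambda(\xi)-V_\lambda(T^*\xi)\|\to0\qquad(\xi\in H).$$
For matrices we use this notation entrywise.

The relation $\rightsquigarrow$ respects sums, products, adjoints and uniform norm limits, and hence continuous functional calculus. We have $\psi_\lambda(b)\rightsquigarrow\pi(b)$ and $T^{V_\lambda}\rightsquigarrow T$. We may always replace $(\psi_\lambda,V_\lambda)$ by $(\psi_\lambda\oplus\psi_0,V_\lambda\oplus0)$ for another model $\psi_0$; we call this *adding* $\psi_0$.

### 5.2. Adjoining generators

Call a unital homomorphism $B\to B'$ between good algebras a *good step* if there is a model $\psi_0$ of $B$ such that $\psi\oplus\psi_0$ factors through $B'$ for every model $\psi$ of $B$.

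**Lemma 5.2.** *Let $B$ be good, $h\in B_{sa}$ noninvertible, and $\varepsilon>0$. There is a good step $B\to B'$ such that the image of $h$ has distance at most $\varepsilon$ from the invertible self-adjoint elements. If $B$ is RFD, so is $B'$.*

*Proof.* Let $\mathcal R$ consist of the triples $(\pi,y,\operatorname{sgn}y)$, where $\pi$ is a representation of $B$ and $y$ is an invertible self-adjoint operator with $\|y-\pi(h)\|<\varepsilon$. Freely adjoin two self-adjoint generators to $B$. Let $B'$ be the separated completion for the supremum of the seminorms given by $\mathcal R$.

In $B'$, the first generator has distance at most $\varepsilon$ from $h$, and the second is a sign of the first. This gives the distance assertion. Furthermore, a unital homomorphism $\psi$ from $B$ to any C\*-algebra extends to $B'$ once we choose an invertible self-adjoint element at distance less than $\varepsilon$ from $\psi(h)$.

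Some representation of $B$ has a unit vector $\xi$ annihilated by $h$. Choose models $\psi^l$ and frames $V^l$ with $\|\psi^l(h)V^l(\xi)\|<1/l$, and put $\psi_0=\bigoplus_l\psi^l$. For each $I$, the partial isometries $u_l=V^l(\xi)_{I_l}$ have norm one, tend strictly to zero, and satisfy $\|\psi_0(h)_Iu_l\|\to0$. Hence $\psi_0(h)_I$ is not invertible modulo $P_I\mathcal KP_I$. The same follows for $(\psi\oplus\psi_0)(h)_I$, for every model $\psi$.

Apply Theorem A in each coordinate, and add the same small multiple of the sign in each. This proves:

$(*)$ If $d\in\mathbf M_{sa}$ has all coordinates in $\mathcal K$, then $(\psi\oplus\psi_0)(h)+d$ is a norm limit of invertible self-adjoint elements of $\mathbf M$.

Taking $d=0$ shows that $\psi\oplus\psi_0$ factors through $B'$.

By Lemma 5.1, it remains to approximate each $(\pi,y,\operatorname{sgn}y)\in\mathcal R$. Take a net for $\pi$ and add $\psi_0$. By $(*)$ there are invertible self-adjoint $y_\lambda\in\mathbf M$ with
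$$\|y_\lambda-\psi_\lambda(h)\|<\varepsilon,\qquad\big\|y_\lambda-\psi_\lambda(h)-(y-\pi(h))^{V_\lambda}\big\|\to0.$$
These define models of $B'$, and $y_\lambda\rightsquigarrow y$.

Since $y$ is invertible, there are continuous real functions $g,f$ on $\mathbb R$ with $|\operatorname{sgn}-g|\le f$ and $f=0$ on the spectrum of $y$. Then $g(y_\lambda)\rightsquigarrow\operatorname{sgn}y$, and
$$\|(\operatorname{sgn}y_\lambda-g(y_\lambda))V_\lambda(\xi)\|\le\|f(y_\lambda)V_\lambda(\xi)\|\to0$$
for every $\xi$. So $\operatorname{sgn}y_\lambda\rightsquigarrow\operatorname{sgn}y$. Convergence on generators implies convergence on all of $B'$. Thus $B'$ is good.

If $B$ is RFD, repeat the last two paragraphs in the matrix version. No $\psi_0$ is needed, since invertible self-adjoint matrices are dense. ∎

**Lemma 5.3.** *Let $B$ be good, and let $e,f\in M_n(B)$ be projections. Suppose $\psi_0(f)$ is large for some model $\psi_0$. There is a good step $B\to B'$ such that $e\precsim f$ over $B'$. If $B$ is RFD and has a finite-dimensional representation $\rho$ with $\operatorname{rank}\rho(e)<\operatorname{rank}\rho(f)$, then $B'$ is RFD.*

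*Proof.* Let $B'$ be the universal C\*-algebra generated by a unital image of $B$ and the entries of an $n\times n$ matrix $w$, subject to $w^*w=e$ and $fw=w$. For every model $\psi$, largeness gives $u\in M_n(\mathbf M)$ with
$$u^*u=(\psi\oplus\psi_0)(e),\qquad uu^*\le0\oplus\psi_0(f). \tag{5.3}$$
So $\psi\oplus\psi_0$ factors through $B'$.

Let $(\pi,w)$ be a representation of $B'$. Take a net for $\pi$, add $\psi_0$, and choose $u_\lambda$ as in (5.3). Put
$$t_\lambda=\psi_\lambda(f)\,w^{V_\lambda}\,\psi_\lambda(e),\qquad d_\lambda=(\psi_\lambda(e)-t_\lambda^*t_\lambda)^{1/2},\qquad w_\lambda=t_\lambda+u_\lambda d_\lambda.$$
The contraction $t_\lambda$ lies in the first summand, while $u_\lambda$ has range in the second. Hence $w_\lambda^*w_\lambda=\psi_\lambda(e)$ and $\psi_\lambda(f)w_\lambda=w_\lambda$. We have obtained models of $B'$.

Now $t_\lambda\rightsquigarrow w$, so $d_\lambda\rightsquigarrow0$. The entries of $u_\lambda^*$ annihilate every $V_\lambda(\xi)$, so $u_\lambda d_\lambda\rightsquigarrow0$ as well. Thus $w_\lambda\rightsquigarrow w$, and $B'$ is good.

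In the matrix version, take for $\psi_0$ a multiple of $\rho$, depending on $\lambda$. By the rank inequality, (5.3) can be solved when this multiple is large enough. The rest of the argument is unchanged. ∎

**Proposition 5.4.** *Every good algebra $B_0$ begins a sequence of good steps $B_0\to B_1\to\cdots$ whose limit is simple and has real rank zero. If $B_0$ is RFD, all $B_n$ can be chosen RFD.*

*Proof.* We first show that a good step can make any nonzero projection $f$ of a good algebra $B$ full. Approximate a representation in which $f$ fixes a unit vector $\xi$. We obtain a model and frame with $\|\psi(f)V(\xi)-V(\xi)\|<1$. So the uniform projection $V(\xi)^*V(\xi)$ is subequivalent to $\psi(f)$.

By (5.2), the model $\psi_0=\psi\oplus\psi\oplus\cdots$ makes $N\cdot\psi_0(f)$ large for all sufficiently large $N$. Lemma 5.3 therefore lets us impose $1\precsim N\cdot f$. If $B$ is RFD, choose a finite-dimensional $\rho$ with $\rho(f)\ne0$ and take $N>\dim\rho$. The step then preserves RFD.

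Now enumerate diagonally countable dense sets of self-adjoint elements and of projections in all the algebras as they are constructed. Apply Lemma 5.2, with arbitrarily small $\varepsilon$, to the image of each listed self-adjoint element, unless that image is invertible. Make the image of each listed projection full, unless it is zero.

The limit has real rank zero. Each of its nonzero projections is equivalent to the image of a listed projection, and so is full. Every nonzero closed ideal contains a nonzero projection, so the limit is simple. ∎

### 5.3. The two examples

*Proof of Theorem C.* Since $\mathbb C$ is good and $2\cdot1_{\mathbf M}$ is large, Lemma 5.3 gives a good algebra $B_0$ in which $3\cdot1\precsim2\cdot1$. Let $B=\varinjlim B_n$ be given by Proposition 5.4. Then $M_2(B)$ is infinite.

Suppose $1_B$ were infinite. Infinite projections in simple C\*-algebras are properly infinite [Cu], so $2\cdot1\precsim1$ would hold over some $B_n$. A model of $B_n$ would then give $2\cdot P_I\precsim P_I$, contradicting (5.1). Thus $B$ is finite.

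Write $x=[1_B]$ and $2x=3x+z$, and put $y=2x+z$. Then $x+y=2x$, and hence $2y=(x+y)+x+z=2x$. But $y\ne x$, since $1_B$ is finite. So $B$ is not separative. ∎

*Proof of Theorem D.* Start with $\mathbb C^2$, generated as a unital algebra by a projection $e$. Use Lemma 5.3 to impose
$$\operatorname{diag}(e,e,1,1)\precsim\operatorname{diag}(1,1,1,0).$$
The character $e\mapsto0$ satisfies the rank condition, so the resulting algebra $B_0$ is good and RFD. Let $B=\varinjlim B_n$ be given by Proposition 5.4, with every $B_n$ RFD. Each $B_n$ has a tracial state. By compactness $B$ has one, and it is faithful because $B$ is simple.

The model of $\mathbb C^2$ with $\psi(e)=1$ satisfies $\theta\precsim2\cdot\psi(e)_I$ for all $I$. This property survives adding any model. Since every step is good, each $B_n$ has a model with this property. By (5.1), $2\cdot e\not\precsim1$ over each $B_n$, and hence over $B$.

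Put $x=[1_B]$. The imposed relation gives $2[e]+2x+z=3x$ for some $z$. Then $y=2[e]+z$ satisfies $y+2x=x+2x$, but $y\ne x$. So cancellation fails. ∎
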